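\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\rz}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ps}{\mathscr{P}}
\newcommand{\ns}{\mathscr{N}}
\newcommand{\ds}{\mathscr{D}}
\newcommand{\fx}{\mathcal{F}}
\newcommand{\hx}{\mathcal{H}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{Exponential decay of correlations in large $N$ matrix quantum mechanics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $D$ Hermitian $N\times N$ matrix oscillators at positive temperature, with a generic quartic interaction and a sextic stabilizing term. For $D$ large but fixed, and for every sufficiently small nonzero 't Hooft coupling $\lambda$, we prove that the real-time two-point functions of matrix-valued observables have a limit as $N\to\infty$ which relaxes exponentially, at a rate proportional to $|\lambda|$. In particular, the propagator has an analytic spectral density supported on the whole real line. This establishes, for these models and observables, the weak coupling thermalization predicted by Festuccia and Liu.
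\end{abstract}
\maketitle

\section{Introduction}
Deriving irreversible behavior from Hamiltonian dynamics is one of the oldest problems of statistical mechanics. Matrix quantum mechanics offers a sharp form of it. A confined system of $N\times N$ matrices has discrete spectrum, so its thermal correlation functions are almost periodic in time. At strong coupling, however, such systems are expected to describe black holes, and their correlations should decay exponentially once $N$ has been sent to infinity \cite{Ma03}. At zero coupling there is no decay even for $N=\infty$. Festuccia and Liu \cite{FL07} argued that the free theory is exceptional: in a generic model with several matrices, any nonzero coupling should produce a continuous spectrum. See \cite{FLMO23} for the relation with type III$_1$ factors. The prediction may be put as follows.

\begin{question}\label{q1}
In a generic model with finitely many matrices, do the planar thermal two-point functions decay at large times, however weak the coupling is?
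\end{question}

The evidence in \cite{FL07} consists of a divergent subseries of planar diagrams and a statistical argument. Iizuka and Polchinski \cite{IP08} replaced the problem by that of a vector probe coupled to a matrix without self-interaction, for which the Schwinger--Dyson equation closes; Gesteau and Santilli \cite{GS24} determined the large $N$ algebras of a class of toy models. For self-interacting matrices, closed equations have been obtained by also sending the number of matrices to infinity \cite{Fe17}, or by expanding in its inverse \cite{AIK24}. We know of no earlier proof of exponential decay for a fixed number of self-interacting matrices.

Even the form of the decay has been unclear. The model of \cite{IP08} shows a power law at weak coupling, which its authors suspected to be an artifact. A power law is also observed in the integrable classical one-matrix model \cite{DLXY26}. Thus there is a second problem, which is part of the question in \cite[Section 2.3]{FL07} on the persistence of the analytic structure seen at strong coupling.

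\begin{question}\label{q2}
Is the decay exponential at weak coupling?
\end{question}

We answer both questions affirmatively for matrix-valued observables, when the number of matrices exceeds a constant depending on the temperature.

A \emph{quartic interaction} is a tensor $T\in(\cz^D)^{\otimes4}$ with $T_{ijkl}=T_{jkli}=\overline{T_{lkji}}$. Fix $h\ge\|T\|_1^2$, where $\|T\|_1=\sum|T_{ijkl}|$. For real $\lambda$ put
\[
V_\lambda=\frac12S+\frac\lambda4\sum_{i,j,k,l}T_{ijkl}X_iX_jX_kX_l+h\lambda^2S^3,\qquad S=\sum_{i=1}^DX_i^2 .
\]
The last term makes the potential confining. On the $L^2$ space of $D$-tuples of Hermitian $N\times N$ matrices, consider
\[
H=N\Tr\Big(\frac12\sum_iP_i^2+V_\lambda(X)\Big),\qquad (P_i)_{pq}=-\frac{\ii}{N}\frac{\partial}{\partial(X_i)_{qp}} .
\]
Let $\langle\cdot\rangle$ be the Gibbs state of $H$ at inverse temperature $\beta$, and let $\tr=N^{-1}\Tr$. For $A,B\in\cz\langle X_1,\dots,X_D\rangle$ define
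\[
G_N(t)=\big\langle\tr\big(B\,e^{\ii tH}Ae^{-\ii tH}\big)\big\rangle ,
\]
where the time evolution is applied to each matrix entry of $A$. By a \emph{Gaussian interaction} we mean the centered Gaussian element of the real vector space of quartic interactions for which $\E\,T_\alpha\overline{T_{\alpha'}}$ is $D^{-3}$ times the number of cyclic rotations taking the multi-index $\alpha$ to $\alpha'$.

\begin{theorem}\label{main}
There is an absolute constant $\gamma_0>0$ with the following property. Let $\beta>0$ and let $T$ be a Gaussian interaction. With probability tending to one as $D\to\infty$, there is for each $h\ge\|T\|_1^2$ a number $\lambda_0>0$ such that, whenever $0<|\lambda|<\lambda_0$ and $\gamma=\gamma_0|\lambda|/\sinh(\beta/2)$:
\begin{enumerate}
\item[(i)] For all $A,B$ the limit $G(t)=\lim_NG_N(t)$ exists, locally uniformly on $\rz$.
\item[(ii)] There are constants $G_\infty$ and $C_{A,B,\lambda}$ with
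\[
|G(t)-G_\infty|\le C_{A,B,\lambda}\,e^{-\gamma|t|},\qquad t\in\rz .
\]
If $B$ is odd, then $G_\infty=0$.
\item[(iii)] For $A=B=X_i$, the function $G$ is the Fourier transform of a density which is analytic in the strip $|\operatorname{Im}\omega|<\gamma$ and has support $\rz$.
\end{enumerate}
\end{theorem}

Note that $D$ and $\lambda$ are fixed before $N\to\infty$ and $t\to\infty$, and that all planar diagrams are retained. The order $|\lambda|$ of the rate is optimal in the sense of Remark \ref{sharp}.

Randomness is used only to verify a deterministic condition. Define $c\colon\cz^D\to(\cz^D)^{\otimes3}$ by $ce_i=\sum T_{ijkl}\,e_j\otimes e_k\otimes e_l$, and let $\Pi$ be the orthogonal projection onto $\cz\sum_ie_i\otimes e_i$. For $0<\eta\le1$, we call $T$ \emph{$\eta$-melonic} if each of the matrices
\begin{equation}\label{melonic}
\begin{gathered}
(T_{ijkl})_{(i,j),(k,l)},\qquad \Big(\sum_kT_{ijkk}\Big)_{i,j},\\
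c^*c-1,\qquad(1\otimes c^*)(c\otimes1)-\Pi,\qquad(1\otimes1\otimes c^*)(c\otimes1\otimes1)
\end{gathered}
\end{equation}
has operator norm at most $\eta$.

\begin{theorem}\label{det}
For every $\beta>0$ there are $\eta>0$ and $D_0$ such that, if $D\ge D_0$ and $T$ is $\eta$-melonic, then for each $h\ge\|T\|_1^2$ the conclusions of Theorem \ref{main} hold for all sufficiently small $\lambda\ne0$.
\end{theorem}

An explicit example is $D^{-1/2}\sum_{i,j}\Tr(X_iX_jX_iX_j)$, which is the $O(D)$-invariant version of the interaction used as an illustration in \cite{FL07}.

Our results do not cover the full prediction of \cite{FL07}, which is formulated for gauged models, for any $D\ge2$, and for connected correlations of gauge-invariant operators. As in the basic model of \cite{IP08}, we impose no singlet constraint and study operators with open matrix indices. We do not treat connected correlations of two traces, small $D$, or the commutator-squared interaction.

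We now describe the proof and the earlier ideas on which it draws. In the basis of Anshelevich's free Appell polynomials \cite{An04}, the planar Heisenberg generator is a sum of local operations on words. Its resonant part replaces one letter by three, or three by one, and the first operation wins. This is the operator growth studied in \cite{PCASA19}; here it takes the form of a positive commutator, as in Mourre's theory \cite{Mo81}. A complex deformation then makes the generator dissipative. Such deformations go back to \cite{AC71}, and were used for return to equilibrium in \cite{JP96} and for Anosov maps in \cite{FRS08}.

There is one serious obstacle. The matrix $\sum_i[X_i,P_i]$ is conserved, so its powers are arbitrarily long words which do not decay at all. An error proportional to the length of a word is therefore not acceptable, however small its coefficient. We adjoin the conserved matrix as a redundant letter and add to the generator a damping term which represents zero. All errors are then proportional to the number of the \emph{other} letters, and so is the dissipation.

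Section 2 constructs the planar state and recalls the Appell calculus. Section 3 sets up the algebra of local operators. In Section 4 we construct the dissipative generator and prove Theorem \ref{det}. Section 5 treats Gaussian interactions.

\section{Preliminaries}

\subsection{Notation}
Fix $\beta$ and put
\[
n=\frac1{e^\beta-1},\qquad\mu=\sqrt{n(n+1)}=\frac1{2\sinh(\beta/2)} .
\]
Constants $C$ and $O(\cdot)$ depend only on $\beta$, while $C_T$ and $O_T(\cdot)$ may also depend on $D,T,h$. We always take $D$ large in terms of $\beta$, and then $|\lambda|$ small in terms of $\beta,D,T,h$.

Let $\ps$ be the free $*$-algebra on self-adjoint $X_i,P_i$, $1\le i\le D$. We call $a_i^\pm=(X_i\mp\ii P_i)/\sqrt2$ an \emph{$a$-letter} of \emph{flavor} $i$ and \emph{charge} $\pm1$. Charges add under multiplication. Let $U=V_\lambda-S/2$, and let $\ds_i$ be the cyclic derivative in $X_i$. The map $\ii[H,\cdot]$ acts on polynomials by the $*$-derivation
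\[
\delta X_i=P_i,\qquad\delta P_i=-X_i-\ds_iU .
\]
Write $\delta=\delta_0+\lambda\delta_1+\lambda^2\delta_2$. Then
\begin{equation}\label{delta}
\delta_0a_i^s=\ii s\,a_i^s,\qquad
\delta_1a_i^s=\frac{\ii s}4\sum_{j,k,l}T_{ijkl}\sum_{r_1,r_2,r_3=\pm}a_j^{r_1}a_k^{r_2}a_l^{r_3}.
\end{equation}
Put
\[
J=\sum_i(a_i^-a_i^+-a_i^+a_i^-)=-\ii\sum_i[X_i,P_i].
\]
Since $\sum_i[X_i,\ds_iU]=0$, we have $\delta J=0$.

Let $\fx$ be the span of the words in the $a$-letters and one more letter $z$, of charge zero. We write $w\mapsto\bar w$ for the homomorphism $\fx\to\ps$ which fixes the $a$-letters and satisfies
\[
\bar z=D^{-1/4}J .
\]
We identify $\ps$ with the span of the $z$-free words in $\fx$, and put $\delta z=0$.

\subsection{The planar functional}
For a $z$-free word $w$, expand $\langle\tr w\rangle$ in its Dyson series, regarded as a formal power series in $\lambda$. By Wick's theorem, each coefficient is a finite sum over connected ribbon graphs \cite{BIPZ78}. A graph has one external vertex, carrying the letters of $w$, and internal vertices of degree $4$ or $6$, whose times are integrated over $[0,\beta]$. It carries the factor $N^{-2\,\mathrm{genus}}$. The edge weights are the free thermal two-point functions, which are diagonal in the flavor and bounded by $C$. An edge joining two external letters has weight $n+1$ if they occur in the order $a_i^-,a_i^+$, weight $n$ if they occur in the order $a_i^+,a_i^-$, and weight zero otherwise.

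Let $\varphi(w)=\varphi_\lambda(w)$ be the sum of the planar graphs. The number of rooted planar maps grows exponentially in the number of edges \cite{Tu63}. Hence the coefficient of $\lambda^k$ is at most $C^{|w|}C_T^k$, and for small $\lambda$ the series converges absolutely with
\begin{equation}\label{moment}
|\varphi(w)|\le R_0^{|w|},\qquad R_0=R_0(\beta).
\end{equation}
The functional $\varphi$ vanishes on words of odd length. The identity $\langle[H,\tr w]\rangle=0$ holds order by order in $\lambda$, so
\begin{equation}\label{inv}
\varphi\circ\delta=0 .
\end{equation}

For a nonempty word $w=y_1\cdots y_d$ in $\fx$, let $\kappa(w)=\kappa_\lambda(w)$ be the free cumulant of $(\bar y_1,\dots,\bar y_d)$ with respect to $\varphi$. Thus $\varphi(\bar w)=\sum_\pi\kappa_\pi$, where $\pi$ runs over the noncrossing partitions of the positions of $w$ and $\kappa_\pi$ is the product over the blocks \cite{NS06}. Fix $R=e^5\max(1,n^{-1/2})$ and write $|\kappa|_R=\sum_w|\kappa(w)|R^{|w|}$.

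\begin{lemma}\label{cumulants}
\begin{enumerate}
\item[(i)] We have $\kappa_0(w)=0$ unless $w$ has charge zero and has either zero or two $a$-letters. If it has two, of flavors $i,i'$, and has $m$ letters $z$, then $\kappa_0(w)$ is $\delta_{ii'}$ times a number independent of the flavors and of modulus at most $C^{m+1}D^{-m/4}$.
\item[(ii)] We have $|\kappa_0|_R<\infty$ and $|\kappa_\lambda-\kappa_0|_R=O_T(\lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In a planar graph for $\bar w$, delete the external vertex but keep together the two half-edges of each $z$. The components define a noncrossing partition of $w$, and the weight is the product of their weights. Every choice of a noncrossing partition, with a connected planar graph on each block, occurs exactly once. So $\kappa(w)$ is the sum of the graphs with one component.

A component without internal vertices is a cycle of letters $z$, or a path of them joining two $a$-letters. The flavor is constant along it. This proves (i), and also $|\kappa_0(z^m)|\le DC^mD^{-m/4}$. Thus $|\kappa_0|_R<\infty$ for large $D$.

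In a connected graph of order $k\ge1$, every external letter lies on a chain of edges and letters $z$ which ends at an internal vertex. Hence there are at most $6k$ external $a$-letters, and all flavors are determined by those of the at most $6k$ internal half-edges. The words with $m$ letters $z$ therefore contribute at most $(C_T|\lambda|)^k(CRD^{-1/4})^m$ to $|\kappa_\lambda-\kappa_0|_R$ at this order. Summing over $m\ge0$ and $k\ge1$ gives (ii).
\end{proof}

\subsection{The large $N$ limit}
We use two facts about a probability measure which has an even log-concave density with respect to a centered Gaussian measure. Its integral of a convex function is at most the Gaussian integral \cite{Ha04}. It also satisfies $\operatorname{Var}f\le\E\langle\nabla f,\Sigma\nabla f\rangle$, where $\Sigma$ is the Gaussian covariance \cite{BL76}. Both facts pass to path space by finite-dimensional approximation.

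\begin{prop}\label{limit}
For $A,B\in\cz\langle X_1,\dots,X_D\rangle$, the functions $G_N$ converge locally uniformly to the Fourier transform $G$ of a finite complex measure. The function $G$ extends continuously to $0\le\operatorname{Im}t<\beta$ and is analytic in the interior. For small $\tau>0$,
\begin{equation}\label{taylor}
G(\ii\tau)=\sum_{k\ge0}\frac{(\ii\tau)^k}{k!}\varphi(B\,\delta^kA).
\end{equation}
\end{prop}
\begin{proof}
We first check that $\Tr(V_\lambda-S/4)$ is convex. Let $Y$ be a Hermitian tuple and $Q=\sum Y_i^2$, and replace $X$ by $X+sY$. The coefficient of $s^2$ in $\Tr S^3$ is
\[
3\Tr(QS^2)+3\Tr\Big(S\big({\textstyle\sum_i}X_iY_i+Y_iX_i\big)^2\Big)\ge3\Tr(QS^2).
\]
In the trace of a quartic monomial it has six terms. Each has modulus at most $\Tr(QS)$, by the Cauchy--Schwarz inequality and $\|X_iY_j\|_2^2\le\Tr(QS)$. With $u=|\lambda|\|T\|_1S$, the coefficient in $\Tr V_\lambda$ is therefore at least $\Tr Q(\frac12-\frac32u+3u^2)\ge\frac14\Tr Q$, as required.

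By the Feynman--Kac formula, $G_N(\ii\tau)=\E\tr[B(X(\tau))A(X(0))]$ for $0\le\tau\le\beta$. Here the $\beta$-periodic path $X$ has density proportional to $\exp(-N\int_0^\beta\Tr U)$ with respect to the Gaussian measure of covariance $N^{-1}(1-\partial_\tau^2)^{-1}$. Let $\Gamma$ be the kernel of $(1-\partial_\tau^2)^{-1}$; it is continuous and $0<\Gamma\le\Gamma(0)$. By convexity, the path law has an even log-concave density with respect to the Gaussian measure of covariance $N^{-1}(\frac12-\partial_\tau^2)^{-1}$. The two facts above and the standard bound on the norm of a GUE matrix give, after enlarging $R_0$,
\[
\limsup_N\E\|X_i(\tau)\|^d\le R_0^d,\qquad\operatorname{Var}(\tr w)\le C_dN^{-2}
\]
for every word $w$ of length $d$ in the variables $X_i(\tau)$, uniformly in the times. Gaussian integration by parts gives
\begin{align*}
\E\tr(X_i(\tau)w)={}&\sum_{w=uX_i(\sigma)v}\Gamma(\tau-\sigma)\,\E[\tr u\,\tr v]\\
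&-\int_0^\beta\Gamma(\tau-\sigma)\,\E\tr\big(\ds_iU(X(\sigma))\,w\big)\,d\sigma .
\end{align*}
Let $\psi(w)$ be the planar series for such a word. It obeys the bound \eqref{moment} and is continuous in the times. Removing the edge at the first letter shows that it solves the same equation, with $\psi(u)\psi(v)$ in place of $\E[\tr u\tr v]$.

We apply the uniqueness argument of Guionnet and Maurel-Segala \cite[Theorem 2.1]{GMS06}, in the form given for infinitely many variables by Nelson and Zeng \cite[Section 3.5]{NZ18}. Let
\[
\Delta_d=\limsup_N\sup_{|w|=d}|\E\tr w-\psi(w)|\le2R_0^d .
\]
Then $\Delta_0=0$ and
\[
\Delta_{d+1}\le2\Gamma(0)\sum_{k<d}\Delta_kR_0^{d-1-k}+C_T|\lambda|(\Delta_{d+3}+\Delta_{d+5}).
\]
Choose $x>0$ with $R_0x\le\frac12$ and $4\Gamma(0)x^2\le\frac12$. The finite number $\Delta=\sum\Delta_dx^d$ satisfies $\Delta\le[\frac12+C_T|\lambda|(x^{-2}+x^{-4})]\Delta$, so it vanishes for small $\lambda$. Hence $G_N(\ii\tau)$ converges on $[0,\beta]$ to a continuous function.

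If $B=A^*$, then $G_N(t)=\int e^{\ii t\omega}d\rho_N(\omega)$ with $\rho_N$ positive. The continuity theorem for moment generating functions, applied to $e^{-\beta\omega/2}\rho_N$, gives a vague limit $\rho$ of $\rho_N$ which has the limiting Laplace transform on $(0,\beta)$. Continuity at $\tau=0$ shows that no mass is lost. So $\rho_N\to\rho$ weakly. Polarization gives everything except \eqref{taylor}.

Finally, $e^{-\tau H}Ae^{\tau H}=e^{\ii\tau\delta}A$ as formal series in $\lambda$. Each coefficient on the right is a polynomial in the letters which depends on $\tau$ as an entire function. Taking planar parts proves \eqref{taylor} order by order in $\lambda$. By the Leibniz rule,
\begin{equation}\label{growth}
\deg\delta^kA\le\deg A+4k,\qquad\|\delta^kA\|_{\ell^1}\le C_{T,A}^{k+1}\,k!,
\end{equation}
where $\|\cdot\|_{\ell^1}$ is the sum of the moduli of the coefficients. This holds for all $A\in\ps$, even when different powers of $\lambda$ are kept separate. Together with the absolute convergence in \eqref{moment}, it allows us to interchange the two summations for small $\tau$.
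\end{proof}

\subsection{Free Appell polynomials}
A \emph{configuration} on a word $w$ is a pair $(I,\pi)$, where $I$ is a set of positions and $\pi$ is a noncrossing partition of the other positions, no block of which has points on both sides of a point of $I$. The free Appell polynomials \cite{An04} form the linear map $W\colon\fx\to\ps$ defined recursively by $W(\emptyset)=1$ and
\begin{equation}\label{appell}
\bar w=\sum_{(I,\pi)}\kappa_\pi W(w|_I).
\end{equation}
We derive the formulas that we need. Call a configuration on a concatenation $upv$ \emph{admissible} if no block is contained in $u$ or in $v$. For a nonempty word $p$, put
\[
\Lambda(u,p,v)=\sum_{\substack{(I,\pi)\text{ admissible}\\ \emptyset\ne I\subset p}}\kappa_\pi\,p|_I\in\fx,\qquad
e(u,p,v)=\sum_\pi\kappa_\pi\in\cz ,
\]
where the second sum is over the noncrossing partitions of $upv$ all of whose blocks meet $p$. Extend both expressions linearly in $p$.

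\begin{lemma}\label{product}
For nonempty words $w$ and $p$, and any words $u,v$,
\begin{gather}
\varphi(W(w))=0,\qquad\delta W(w)=\sum_{w=w_1yw_2}W(w_1)\,\delta y\,W(w_2),\label{leibniz}\\
W(u)\,\bar p\,W(v)=\sum_{\substack{u=u''u'\\ v=v'v''}}\Big[W\big(u''\Lambda(u',p,v')v''\big)+e(u',p,v')\,W(u'')W(v'')\Big].\label{triple}
\end{gather}
Here $y$ denotes a single letter.
\end{lemma}
\begin{proof}
The terms of \eqref{appell} with $I=\emptyset$ sum to $\varphi(\bar w)$, which gives the first identity by induction. For the second, expand $\bar w_1$ and $\bar w_2$ in $\delta\bar w=\sum\bar w_1\,\delta y\,\bar w_2$. A pair of configurations on $w_1,w_2$ is the same as a configuration on $w$ whose set $I$ contains $y$. Now compare with the result of applying $\delta$ to \eqref{appell}, and use induction.

Next we claim that, even for empty $p$,
\begin{equation}\label{admissible}
W(u)\,\bar p\,W(v)=\sum_{(I,\pi)\text{ admissible}}\kappa_\pi W\big((upv)|_I\big).
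\end{equation}
Given any configuration on $upv$, its blocks contained in $u$ define a configuration $(I_1,\pi_1)$ on $u$, and likewise we obtain $(I_2,\pi_2)$ on $v$. What remains is an admissible configuration on $(u|_{I_1})p(v|_{I_2})$. This decomposition is a bijection. Comparing \eqref{appell} for $upv$ with its versions for $u$ and $v$ proves \eqref{admissible} by induction on $|u|+|v|$.

In a term of \eqref{admissible}, let $u'$ and $v'$ consist of the letters of $u$ and $v$ whose blocks meet $p$. By admissibility and the absence of crossings, $u'$ is a suffix of $u$ and $v'$ is a prefix of $v$. If $I$ meets $p$, then no block joins $u$ to $v$, so all letters of $u''$ and $v''$ lie in $I$. These terms give the first part of \eqref{triple}. If $I$ does not meet $p$, we have a partition counted by $e(u',p,v')$ together with an arbitrary admissible configuration on $u''v''$. By \eqref{admissible} with empty middle word, these give the second part.
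\end{proof}

\section{The local operator formalism}

\subsection{Kernels and their norms}
Declare the letters to be orthogonal, with
\[
\|a_i^+\|^2=n+1,\qquad\|a_i^-\|^2=n,\qquad\|z\|=1 .
\]
Let $K=\cz^D\otimes\cz^2$ be the span of the $a$-letters. A \emph{pattern} is a word $\sigma$ in the two symbols $a,z$. Let $K_\sigma$ be the corresponding Hilbert tensor product of copies of $K$ and $\cz z$, so that $\fx=\bigoplus_\sigma K_\sigma$.

\begin{defn}
A \emph{kernel} is a family $k$ of linear maps $k_{\sigma',\sigma}\colon K_\sigma\to K_{\sigma'}$, called its \emph{components}, where $\sigma'$ is nonempty and \emph{$\sigma$ contains at least one $a$}. Its norms and its local operator are
\[
\|k\|_r=\sum_{\sigma,\sigma'}e^{r(|\sigma|+|\sigma'|)}\|k_{\sigma',\sigma}\|,\qquad\hat kw=\sum_{w=uw'v}u\,k(w')\,v .
\]
For a functional $f$ on $\fx$, or a formal vector $f=(f_\sigma)$, we put $\|f\|_r=\sum_\sigma e^{r|\sigma|}\|f_\sigma\|$.
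\end{defn}

In $\hat k\hat k'$, call a term \emph{overlapping} if the input of $k$ contains an output letter of $k'$. Since outputs are nonempty, the other terms act on disjoint intervals of the original word, and they cancel in the commutator. Thus $[\hat k,\hat k']$ is the local operator of a kernel $[k,k']$, the signed sum of the overlapping compositions.

\begin{lemma}\label{cauchy}
For $r\ge0$,
\[
\|f\hat k_1\cdots\hat k_m\|_r\le m!\,\|f\|_{r+1}\prod_i\|k_i\|_{r+1},\qquad
\|(\ad k)^mk'\|_r\le m!\,\|k\|_{r+1}^m\|k'\|_{r+1}.
\]
The first bound also holds for the action on vectors.
\end{lemma}
\begin{proof}
Fix one component of every factor, and let $d$ be the sum of the lengths of all their patterns. Each of the $m$ steps has at most $d$ placements, and every resulting component has total pattern length at most $d$. Use $d^m\le m!\,e^d$ and sum over the components.
\end{proof}

Suppose $\|k\|_{r+1}\le\frac14$. Then the series $e^{\pm\hat k}$ and $e^{\ad k}$ have norm at most $2$ from $\|\cdot\|_{r+1}$ to $\|\cdot\|_r$, and
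\begin{equation}\label{second}
\|e^{\ad k}k'-k'-[k,k']\|_r\le2\|k\|_{r+1}^2\|k'\|_{r+1}.
\end{equation}
If moreover $r\ge1$ and $f,\xi,k'$ have finite norm $\|\cdot\|_{r+1}$, then
\begin{equation}\label{conj}
(fe^{-\hat k})(e^{\hat k}\xi)=f(\xi),\qquad fe^{-\hat k}\,\widehat{e^{\ad k}k'}=f\hat k'e^{-\hat k}.
\end{equation}
Indeed, these are identities of power series in $\hat k$. After expanding, the terms of degree $m$ have total norm at most a constant times $(m+1)(3/4)^m$, so they may be rearranged.

\subsection{A form bound}
For $\sigma=z^{m_0}az^{m_1}\cdots az^{m_d}$, call $m_0,\dots,m_d$ the \emph{gaps} of $\sigma$, and put $\theta(\sigma)=\prod_i(1+m_i)$. Let $\hx$ be the Hilbert sum of the spaces $K_\sigma$ with $d\ge1$, with the norm
\[
\|\xi\|_\hx^2=\sum_\sigma\theta(\sigma)^2\|\xi_\sigma\|^2 .
\]
Let $\ns\ge1$ be the operator which counts the $a$-letters. In inner products we discard components along the words $z^m$, $m\ge0$. Since $1\le\theta(\sigma)\le2^{|\sigma|}$, we have $\|\xi\|_\hx\le\|\xi\|_1$, and $|f(\xi)|\le\|f\|_0\|\xi\|_\hx$ for $\xi\in\hx$.

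The purpose of the weight $\theta$ is to give an estimate which does not involve the number of letters $z$.

\begin{lemma}\label{form}
For every kernel $k$ and finitely supported $\xi\in\hx$,
\[
|\langle\xi,\hat k\xi\rangle_\hx|\le3\|k\|_1\langle\xi,\ns\xi\rangle_\hx .
\]
\end{lemma}
\begin{proof}
We may assume that $k$ has a single component $K_\sigma\to K_{\sigma'}$, of norm one. On the subspace $\ns=d$, write $\hat k=\sum_{i=1}^dk^{(i)}$, where $k^{(i)}$ places the first $a$ of $\sigma$ on the $i$-th $a$-letter of the word. We claim that $\|k^{(i)}\|\le3\cdot2^{|\sigma'|}$.

If $\sigma'$ contains an $a$, then $k^{(i)}$ acts injectively on patterns and increases $\theta$ by a factor of at most $2^{|\sigma'|}$. If $\sigma'$ is a power of $z$, then two gaps merge. Let $m,m'$ be the lengths of the runs of letters $z$ immediately to the left and right of the input interval. The output pattern determines the input pattern up to the choice of $m,m'$ with a given sum $M$. The ratio of the weights is at most $2^{|\sigma'|}(1+M)/((1+m)(1+m'))$, and
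\[
\sum_{m+m'=M}\frac{(1+M)^2}{(1+m)^2(1+m')^2}\le\sum_{m+m'=M}\Big(\frac1{1+m}+\frac1{1+m'}\Big)^2<9 .
\]
The claim follows from the Cauchy--Schwarz inequality.

Thus $\hat k$ maps $\{\ns=d\}$ into $\{\ns=d'\}$ with norm at most $3d\,2^{|\sigma'|}$, where $d'-d$ is constant. If $d'\ge1$, then $d\le(1+|\sigma|)d'$, and so $d\le2^{|\sigma|}\sqrt{dd'}$. Apply the Cauchy--Schwarz inequality to the sum over $d$.
\end{proof}

If no input or output pattern of $k$ contains $z$, then $\hat k$ preserves $\theta$. In this case the formal adjoint of $\hat k$ on $\hx$ is $\widehat{k^*}$.

\subsection{The generator as a local operator}
Let $\Omega=J/(\mu\sqrt{2D})$, a unit vector of $K\otimes K$, and put
\[
p_0=\frac{D^{-1/4}}{\mu\sqrt2}\,z-\Omega\in\fx,\qquad\text{so that }\bar p_0=0 .
\]
Define two kernels by
\begin{equation}\label{kernels}
\ell(w)=\sum_{w=uyv}\Lambda(u,\delta y,v),\qquad
\nu(w)=\sum_{w=uyy'v}\langle\Omega,yy'\rangle\,\Lambda(u,p_0,v),
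\end{equation}
where $y,y'$ are $a$-letters. For $B\in\ps$, define $f_B(w)=\varphi(B\,W(w))$.

\begin{lemma}\label{intertwine}
We have $W\hat\ell=\delta W$ and $W\hat\nu=0$. Consequently $f_B\hat\ell=-f_{\delta B}$ and $f_B\hat\nu=0$.
\end{lemma}
\begin{proof}
Put $e_\delta(w)=\sum_{w=uyv}e(u,\delta y,v)$. By Lemma \ref{product},
\[
\delta W(w)=W(\hat\ell w)+\sum_{w=uw'v}e_\delta(w')\,W(u)W(v).
\]
Apply $\varphi$. By \eqref{inv} and \eqref{leibniz}, we get $\sum e_\delta(w')\varphi(W(u)W(v))=0$. The term with $w'=w$ is $e_\delta(w)$, so $e_\delta=0$ by induction on the length. This proves the first identity.

Similarly, applying $\varphi$ to \eqref{triple} with $p=p_0$ gives $e(u,p_0,v)=0$ by induction. Hence $W(\hat\nu w)=\sum_{w=uyy'v}\langle\Omega,yy'\rangle W(u)\bar p_0W(v)=0$. The last assertions follow from \eqref{inv}.
\end{proof}

Let $\ell_0$ be the kernel $a_i^s\mapsto\ii s\,a_i^s$. Let $\ell_1$ and $\nu_0$ be given by \eqref{kernels}, with $\delta_1$ in place of $\delta$ and $\kappa_0$ in place of $\kappa$.

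\begin{lemma}\label{bounds}
The kernels $\ell_1$ and $\nu_0$ have finite norm $\|\cdot\|_5$, and in that norm
\[
\ell=\ell_0+\lambda\ell_1+O_T(\lambda^2),\qquad\nu=\nu_0+O_T(\lambda).
\]
Moreover $\|f_B\|_5\le C_T^{\deg B}\|B\|_{\ell^1}$.
\end{lemma}
\begin{proof}
In a term of $\Lambda(u,p,v)$, every block consists of a nonempty subword of $p$ and a possibly empty interval of $u$ or of $v$. There are at most $8^{|p|}$ possible restrictions of the configuration to $p$. Once this restriction and the words on those intervals are given, $u$, $v$ and the configuration are determined. Summing block by block, we see that $\kappa\mapsto\Lambda(\cdot,p,\cdot)$ is a bounded polynomial map of degree at most $|p|$, from the norm $|\cdot|_R$ to the $\ell^1$ norm with weight $R^{|u|+|v|}$.

A component of a kernel $k$ has norm at most $\sum_w\|k(w)\|/\|w\|$, summed over its input words, and the outputs in \eqref{kernels} have length at most five. By the choice of $R$, the kernels in \eqref{kernels} are therefore locally Lipschitz functions of $\kappa$ for the norm $\|\cdot\|_5$. The contribution of $\delta_0$ is exactly $\ell_0$, because $\Lambda(u,y,v)=0$ for a letter $y$ unless $u=v=\emptyset$. Now use Lemma \ref{cumulants}(ii).

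For a nonempty monomial $B$, formula \eqref{triple} gives $f_B(w)=e(\emptyset,B,w)$. The same summation bounds $\|f_B\|_5$ by $(4+4|\kappa|_R)^{\deg B}$. The case $B=1$ follows from \eqref{leibniz}.
\end{proof}

\section{Construction of a dissipative generator}
From now on $T$ is $\eta$-melonic.

\subsection{The resonant part}
Write $\ell_1=\sum_q\ell_1^{(q)}$, where $\ell_1^{(q)}$ changes the charge by $q$. By \eqref{delta} and Lemma \ref{cumulants}(i), only $q=0,\pm2,\pm4$ occur. We have
\begin{equation}\label{charge}
[\ell_0,\ell_1^{(q)}]=\ii q\,\ell_1^{(q)}.
\end{equation}
Passing to one of these parts is an average of unitary conjugations with phases, so it does not increase the norm of any component.

On the charge space $\cz^2$, with basis $a^\pm$, define
\[
c_0a^s=\frac{s}{\sqrt3\,\mu}\sum_{r_1+r_2+r_3=s}a^{r_1}a^{r_2}a^{r_3}.
\]
The three words in the sum have squared norm $\mu^2\|a^s\|^2$, so $c_0$ is an isometry. Put
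\[
b=c\otimes c_0\colon K\to K^{\otimes3},\qquad g=\sqrt3\,\mu/4 .
\]

\begin{lemma}\label{leading}
In the norm $\|\cdot\|_5$,
\[
\ell_1^{(0)}=\ii g(b+b^*)+O(\eta+D^{-1/4}),\qquad\nu_0=-\Omega\Omega^*+O(D^{-1/4}).
\]
\end{lemma}
\begin{proof}
Consider a configuration contributing to $\ell_1$. Every block meets the cubic word $p$ coming from $\delta_1y$. By Lemma \ref{cumulants}(i), it has exactly two $a$-letters and identifies their flavors. If both lie in $p$, they are adjacent, since $I\subset p$ is nonempty and is not enclosed by a block. Also, $I$ is an interval of $p$. So, once the charges are fixed, the term acts on the flavors in one of the following ways, up to transposition and permutation of tensor factors:
\begin{itemize}
\item from one $a$-letter to three, or from three to one, by $c$;
\item from two $a$-letters to two, by the first matrix in \eqref{melonic};
\item from one $a$-letter to one, by the second matrix in \eqref{melonic}.
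\end{itemize}
All these maps have norm at most $2$. Apart from flavors, there are at most $C^{m+1}$ terms with $m$ letters $z$ in the input. Their scalar coefficients are at most $C^{m+1}D^{-m/4}$. Hence the terms with $m\ge1$ contribute $O(D^{-1/4})$. The terms with $m=0$ which preserve the length contribute $O(\eta)$. By \eqref{delta}, the component $K\to K^{\otimes3}$ of $\ell_1^{(0)}$ is $\ii gb$.

It remains to find the component $K^{\otimes3}\to K$. Let $\delta'$ be the charge-preserving part of $\delta_1$; it is a $*$-derivation with $\delta'J=0$. If $p\in\ps$ has charge zero, then $\delta_0p=0$. Dividing \eqref{inv} by $\lambda$ and letting $\lambda\to0$ gives $\varphi_0(\delta_1p)=0$. Since $\varphi_0$ vanishes in nonzero charge, it follows that $\varphi_0\circ\delta'=0$. The proof of Lemma \ref{intertwine} now gives $W_0\hat\ell_1^{(0)}=\delta'W_0$, where $W_0$ is the Appell map of $\varphi_0$. For $z$-free words, \eqref{admissible} gives $\varphi_0(W_0(u)^*W_0(v))=\langle u,v\rangle$. Hence $\hat\ell_1^{(0)}$ is skew-symmetric on their span, and the remaining component is $-(\ii gb)^*=\ii gb^*$.

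In $\nu_0$, the term with $u=v=\emptyset$ is $p_0\Omega^*=-\Omega\Omega^*+O(D^{-1/4})$. In every other term, one letter of the inserted $\Omega$ is kept and the other lies in a block with an outside $a$-letter. Besides the functional $\Omega^*$, the flavor map is then $D^{-1/2}$ times the identity. Summing over the letters $z$ as before, these terms contribute $O(D^{-1/2})$.
\end{proof}

\subsection{A positive commutator}

\begin{lemma}\label{mourre}
The local operator of $[b^*,b]+2\Omega\Omega^*$ is at least $\big(\frac16-C\eta-D^{-1}\big)\ns$, as a form on the finitely supported vectors of $\hx$.
\end{lemma}
\begin{proof}
Listing the overlapping compositions gives
\[
[b^*,b]=b^*b+M_2+M_2^*+M_1+M_1^*-bb^*,
\]
where $M_2=(1\otimes b^*)(b\otimes1)$ and $M_1=(1\otimes1\otimes b^*)(b\otimes1\otimes1)$. Put $m_0=(1\otimes c_0^*)(c_0\otimes1)$. By \eqref{melonic},
\[
\|b^*b-1\|\le\eta,\qquad\|M_2-\Pi\otimes m_0\|\le\eta,\qquad\|M_1\|\le\eta .
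\]

We have $2+m_0+m_0^*=L^*L$, where $L=c_0\otimes1+1\otimes c_0$. Writing only the signs of a word, we compute
\begin{align*}
\sqrt3\mu\,L({+}{-})=\sqrt3\mu\,L({-}{+})&=({-}{+}{+}{-})-({+}{-}{-}{+}),\\
\sqrt3\mu\,L({+}{+})&=({-}{+}{+}{+})+2({+}{-}{+}{+})+2({+}{+}{-}{+})+({+}{+}{+}{-}).
\end{align*}
The formula for $L({-}{-})$ is obtained by reversing all charges and the overall sign. So $L^*L$ has eigenvalue $0$ on $({-}{+})-({+}{-})$, eigenvalue $\frac43$ on $({-}{+})+({+}{-})$, and eigenvalue $\frac{10}3$ on $({+}{+})$ and $({-}{-})$. Now $\Omega\Omega^*$ is the tensor product of $\Pi$ with the projection onto the first of these vectors. Therefore
\[
\Pi\otimes(m_0+m_0^*)+2\Omega\Omega^*\ge-\tfrac23\,\Pi\otimes1 .
\]
By Lemma \ref{form}, the form in the statement is at least
\[
(1-C\eta)\ns-\tfrac23\,\widehat{\Pi\otimes1}-\widehat{bb^*}.
\]

The last two operators preserve patterns, so we estimate them on a fixed $K_\sigma$. An $a$-letter is an endpoint of at most two intervals $aa$. Since $\|(\Pi\otimes1)(1\otimes\Pi)\|=D^{-1}$ on $(\cz^D)^{\otimes3}$, the sum of the corresponding projections is at most $1+D^{-1}$. Summing over the $a$-letters counts every interval twice, whence $\widehat{\Pi\otimes1}\le\frac12(1+D^{-1})\ns$.

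Likewise an $a$-letter is an endpoint of at most two intervals $aaa$, and
\[
\|bb^*\otimes1\otimes1+1\otimes1\otimes bb^*\|\le\|b\|^2+\|M_1\|\le1+2\eta ,
\]
as one sees from the Gram matrix of $b\otimes1\otimes1$ and $1\otimes1\otimes b$. Hence $\widehat{bb^*}\le\frac12(1+2\eta)\ns$. Since $1-\frac13-\frac12=\frac16$, the lemma follows.
\end{proof}

\subsection{The deformed generator}
For $\varepsilon>0$ define the kernels
\begin{gather*}
Z=\lambda\sum_{q\ne0}\frac{\ell_1^{(q)}}{\ii q},\qquad Y=\ii\varepsilon\operatorname{sgn}(\lambda)\,(b^*-b),\\
\mathsf m=e^{\ad Y}e^{\ad Z}\big(\ell+4\varepsilon g|\lambda|\,\nu\big).
\end{gather*}
We take $\varepsilon$, and later $\lambda$, so small that $\|Y\|_5,\|Z\|_5\le\frac14$. Then $\|\mathsf m\|_3<\infty$.

\begin{prop}\label{dissipative}
There is an absolute constant $\varepsilon>0$ such that the following holds. If $\eta$ and $D^{-1}$ are small enough in terms of $\beta$, and $\lambda\ne0$ is small enough in terms of $\beta,D,T,h$, then
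\[
\operatorname{Re}\langle\xi,\hat{\mathsf m}\xi\rangle_\hx\le-\gamma\langle\xi,\ns\xi\rangle_\hx,\qquad\gamma=\varepsilon g|\lambda|/4,
\]
for all finitely supported $\xi\in\hx$.
\end{prop}
\begin{proof}
By \eqref{charge}, $[Z,\ell_0]=-\lambda(\ell_1-\ell_1^{(0)})$. Hence Lemmas \ref{bounds} and \ref{leading}, together with \eqref{second}, give in the norm $\|\cdot\|_4$
\begin{align*}
e^{\ad Z}(\ell+4\varepsilon g|\lambda|\nu)={}&\ell_0+\ii g\lambda(b+b^*)-4\varepsilon g|\lambda|\,\Omega\Omega^*\\
&+O\big(|\lambda|(\eta+D^{-1/4})\big)+O_T(\lambda^2).
\end{align*}
The kernel $Y$ preserves the charge, so $e^{\ad Y}\ell_0=\ell_0$. Also
\[
[Y,\ii g\lambda(b+b^*)]=-2\varepsilon g|\lambda|\,[b^*,b].
\]
Using \eqref{second} again, we obtain
\[
\mathsf m=\ell_0+\ii g\lambda(b+b^*)-2\varepsilon g|\lambda|\big([b^*,b]+2\Omega\Omega^*\big)+g|\lambda|\,k,
\]
where
\[
\|k\|_1\le C_0\varepsilon^2+C(\eta+D^{-1/4})+C_T|\lambda| .
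\]
The constant $C_0$ is absolute, because $\|b\|\le2$ and $\|\Omega\|=1$.

The first two terms of $\mathsf m$ give skew-symmetric operators on $\hx$. By Lemmas \ref{form} and \ref{mourre},
\[
\operatorname{Re}\hat{\mathsf m}\le-g|\lambda|\Big(\frac\varepsilon3-3C_0\varepsilon^2-C(\eta+D^{-1/4})-C_T|\lambda|\Big)\ns .
\]
Choose first $\varepsilon$, then $\eta$ and $D_0$, and finally $\lambda_0$, so that each of the three errors is at most $\varepsilon/36$.
\end{proof}

Thus $\gamma=\gamma_0|\lambda|/\sinh(\beta/2)$, with $\gamma_0=\sqrt3\,\varepsilon/32$.

\subsection{Decay results}
The operator $e^{\hat Y}$ is unbounded. We therefore return to the original dynamics through Taylor coefficients and analytic continuation.

\begin{prop}\label{decay}
Under the hypotheses of Proposition \ref{dissipative}, let $A,B\in\ps$ and suppose that $\varphi(BJ^m)=0$ for all $m\ge0$. Then the series $\sum_kt^k\varphi(B\,\delta^kA)/k!$ extends analytically to $\{t\colon\operatorname{dist}(t,[0,\infty))<r\}$ for some $r>0$. On $[0,\infty)$ the extension is bounded by a constant times $e^{-\gamma t}$.
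\end{prop}
\begin{proof}
By \eqref{appell}, there is $\xi_A\in\fx$ with $W(\xi_A)=A$. Put
\[
\xi=e^{\hat Y}e^{\hat Z}\xi_A,\qquad F_k=f_{\delta^kB}\,e^{-\hat Z}e^{-\hat Y}.
\]
Then $\|\xi\|_3<\infty$. By \eqref{growth} and Lemma \ref{bounds}, $\|F_k\|_3\le C_{T,B}^{k+1}k!$. From \eqref{conj}, \eqref{inv} and Lemma \ref{intertwine} we get
\begin{equation}\label{chain}
F_k\hat{\mathsf m}=-F_{k+1},\qquad F_k(\xi)=\varphi(\delta^kB\cdot A)=(-1)^k\varphi(B\,\delta^kA).
\end{equation}
Each $F_k$ vanishes on the words $z^m$. Indeed, local operators annihilate these words, $W(z^m)$ is a polynomial in $J$, and $\varphi(\delta^kB\cdot J^m)=0$. The last equality is the hypothesis if $k=0$, and follows from \eqref{inv} and $\delta J=0$ if $k\ge1$.

Let $Q_s$ be the projection onto the span of the words of length at most $s$ which contain an $a$-letter. This space is finite dimensional, and $Q_s$ is orthogonal in $\hx$. By Proposition \ref{dissipative}, the vector $\xi_s(t)=\exp(tQ_s\hat{\mathsf m}Q_s)Q_s\xi$ satisfies $\|\xi_s(t)\|_\hx\le e^{-\gamma t}\|\xi\|_1$ for $t\ge0$. Hence the functions $g_{k,s}(t)=F_k(\xi_s(t))$ obey
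\[
|g_{k,s}(t)|\le C_{T,B}^{k+1}k!\,\|\xi\|_1e^{-\gamma t},\qquad g_{k,s}'=-g_{k+1,s}-F_k(1-Q_s)\hat{\mathsf m}\xi_s .
\]
By Lemma \ref{cauchy}, the last term is at most $\|F_k(1-Q_s)\|_1\|\mathsf m\|_1\|\xi\|_1$. This tends to zero as $s\to\infty$, because $F_k$ vanishes on the words $z^m$. For the same reason $g_{k,s}(0)\to F_k(\xi)$.

By the Arzel\`a--Ascoli theorem and a diagonal argument, along a subsequence $g_{k,s}\to g_k$ locally uniformly for every $k$. The limits satisfy the same bounds, and $g_k'=-g_{k+1}$. Thus
\[
|g_0^{(k)}(t)|\le C_{T,B}^{k+1}k!\,\|\xi\|_1e^{-\gamma t},\qquad t\ge0,
\]
so $g_0$ extends analytically to a neighborhood of $[0,\infty)$ of fixed width. By \eqref{chain}, $g_0^{(k)}(0)=\varphi(B\,\delta^kA)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
Part (i) is Proposition \ref{limit}. Let $\tilde G(t)=\sum_kt^k\varphi(B\,\delta^kA)/k!$. The polynomial $\delta B$ always satisfies the hypothesis of Proposition \ref{decay}, and its series is $-\tilde G'$. So $\tilde G$ extends analytically to a neighborhood of $[0,\infty)$ of fixed width, and $|\tilde G'(t)|$ is at most a constant times $e^{-\gamma t}$ for $t\ge0$.

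By \eqref{taylor}, $G$ and $\tilde G$ agree on a segment of the positive imaginary axis. They therefore agree on the part of that neighborhood where $0<\operatorname{Im}t<\beta$, and by continuity on $[0,\infty)$. Hence $G(t)$ converges at rate $\gamma$ as $t\to+\infty$. If $B$ is odd, Proposition \ref{decay} applies to $B$ itself, and the limit is zero.

The function $\overline{G(-t)}$ is the correlation function with $(A,B)$ replaced by $(B^*,A^*)$. So $G$ also converges at rate $\gamma$ as $t\to-\infty$. Taking Ces\`aro means, we see that both limits equal the mass at zero of the measure in Proposition \ref{limit}. This proves (ii).

For (iii), Fourier inversion and (ii) give a density which is analytic for $|\operatorname{Im}\omega|<\gamma$. Its integral is $\varphi(X_i^2)=n+\frac12+O_T(\lambda)>0$. Its real zeros are therefore isolated, and its support is $\rz$.
\end{proof}

\begin{rem}\label{sharp}
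Let $A=B=X_i$. The constant $\|F_0\|_0\|\xi\|_1$ in the bound for $G$ stays bounded as $\lambda\to0$. No bound with this property can have a rate of larger order than $|\lambda|$. Indeed, $\delta^2X_i+X_i=-\ds_iU$ and the Cauchy--Schwarz inequality give $|G''+G|\le C_T|\lambda|$ on $\rz$. Hence $|G(2\pi k)-G(0)|\le C_T|\lambda|k$ for all $k\ge1$.
\end{rem}

\section{Application to invariant and Gaussian interactions}
We begin with the $O(D)$-invariant tensor $T_{ijkl}=D^{-1/2}\delta_{ik}\delta_{jl}$. Here $ce_i=D^{-1/2}\sum_je_j\otimes e_i\otimes e_j$, and the five matrices in \eqref{melonic} have norms
\[
D^{-1/2},\quad D^{-1/2},\quad0,\quad0,\quad D^{-1}.
\]
So Theorem \ref{det} applies to it for all large $D$.

Theorem \ref{main} follows from Theorem \ref{det} and the next proposition. We use two standard estimates. A $d\times d'$ matrix of independent standard Gaussians has $\E\|M\|^2\le C(d+d')$. Any centered Gaussian $d\times d'$ matrix satisfies
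\begin{equation}\label{khintchine}
(\E\|M\|)^2\le2\log(d+d')\max\big(\|\E MM^*\|,\|\E M^*M\|\big);
\end{equation}
see \cite[Theorem 4.1.1]{Tr15}.

\begin{prop}
For every $\eta\in(0,1]$, a Gaussian interaction is $\eta$-melonic with probability tending to one as $D\to\infty$.
\end{prop}
\begin{proof}
Let $\Xi$ be a tensor with independent complex Gaussian entries of variance $D^{-3}$. We can realize $T$ as $8^{-1/2}$ times the sum of the eight dihedral images of $\Xi$, where reflections act with complex conjugation. Each image has the law of $\Xi$. It follows that the first two matrices in \eqref{melonic} have expected norm $O(D^{-1/2})$.

For $s=3,2,1$, consider the operators $c^*c$, $(1\otimes c^*)(c\otimes1)$ and $(1\otimes1\otimes c^*)(c\otimes1\otimes1)$, respectively. Each has the form $\Phi_s(T,T)$, where
\[
\Phi_s(T,T')=\sum_{\alpha\in\{1,\dots,D\}^s}A_\alpha(T)\otimes B_\alpha(T').
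\]
Here $A_\alpha$ is the $D^{3-s}\times D$ matrix obtained from $c$ by fixing its last $s$ output indices to be $\alpha$. The matrix $B_\alpha$ is the adjoint of the one obtained by fixing its first $s$ output indices.

The mean $\E\Phi_s(T,T)$ is a sum over four rotations. Each rotation identifies the $8-2s$ free indices in pairs and leaves some number $f\le s$ of unconstrained summations. It thus contributes a matrix with $D^{4-s}$ nonzero entries, all equal to $D^{f-3}$, whose squared Hilbert--Schmidt norm is $D^{2f-s-2}$. This is at most $D^{-1}$ unless $f=s\ge2$. The equality $f=s$ holds only for the rotation which matches each summation index with itself. That rotation contributes $1$ when $s=3$, and $\Pi$ when $s=2$.

It remains to bound the fluctuations. Let $T'$ be an independent copy of $T$. The pair $(T\pm T')/\sqrt2$ has the law of $(T,T')$, and $\Phi_s$ is real bilinear. By Jensen's inequality,
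\begin{align*}
\E\|\Phi_s(T,T)-\E\Phi_s(T,T)\|&\le\E\|\Phi_s(T,T)-\Phi_s(T',T')\|\\
&\le2\,\E\|\Phi_s(T,T')\|\le16\,\E\|\Phi_s(\Xi,\Xi')\|,
\end{align*}
where $\Xi'$ is an independent copy of $\Xi$. Conditionally on $\Xi'$, the matrix $M=\Phi_s(\Xi,\Xi')$ is centered Gaussian, with
\[
\E MM^*=D^{-2}\,1\otimes\sum_\alpha B_\alpha B_\alpha^*,\qquad\E M^*M=D^{-s}\,1\otimes\sum_\alpha B_\alpha^*B_\alpha .
\]
Each of these two sums is the Gram matrix of a rearrangement of $\overline{\Xi'}$ into a matrix with sides at most $D^3$. Its expected norm is therefore $O(1)$. By \eqref{khintchine}, $\E\|M\|=O(\sqrt{\log D/D})$. Markov's inequality completes the proof.
\end{proof}

\end{document}
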